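\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Rotation numbers of pseudo circle boundaries]{The rotation numbers of Siegel disks bounded by a pseudo circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rotation numbers for which an injective holomorphic map can have a relatively compact Siegel disk whose boundary is a pseudo circle, or any indecomposable continuum. They are those for which $\sum (\log\log q_{n+1})/q_n$ diverges. When this series converges, in particular for Brjuno numbers, the dynamics on every Siegel compactum minus its fixed point is semi-conjugate to the rotation.
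\end{abstract}

\maketitle

\section{Introduction}

Handel \cite{Ha} realized the pseudo circle as a minimal set of a smooth area preserving map, and Herman \cite{He} obtained an invariant pseudo circle for a smooth map that is holomorphic on one side of it. P\'erez-Marco \cite{PM5} and Biswas \cite{Bis} placed exotic invariant sets inside the domain of an injective holomorphic map. By bringing Runge's theorem into their scheme, Ch\'eritat \cite{Ch} produced a relatively compact Siegel disk bounded by a pseudo circle. In these constructions the rotation number is not prescribed: its denominators are taken as large as needed along the way. Ch\'eritat ends with the guess that his examples are never of Brjuno type, and with Herman's question of which rotation numbers allow a boundary that is not a Jordan curve.

By a theorem of Rogers \cite{Ro}, the boundary of a bounded irreducible Siegel disk is either indecomposable or \emph{tame}, meaning that the argument of the linearizing coordinate extends continuously to it. We find, for injective maps, exactly which rotation numbers allow an indecomposable boundary. Throughout, $\alpha$ is irrational and $p_n/q_n$ are its convergents.

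\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item[(i)] $\displaystyle\sum_{n\ge3}\frac{\log\log q_{n+1}}{q_n}=+\infty$.
\item[(ii)] Some injective holomorphic map, defined on a simply connected domain, has a Siegel disk of rotation number $\alpha$ that is compactly contained in this domain and whose boundary is a pseudo circle.
\item[(iii)] The same holds with a boundary that is an indecomposable continuum.
\end{enumerate}
\end{theorem}

The obstruction also applies to Cremer points. Let $f(w)=e^{2\pi i\alpha}w+O(w^2)$. A \emph{Siegel compactum} of $f$ is a full continuum $K\supsetneq\{0\}$ such that $f$ is holomorphic and injective near $K$ and $f(K)=K$.

\begin{theorem}\label{thm:tame}
Assume that the series in \textup{(i)} converges. For every Siegel compactum $K$ there is a continuous map $\theta:K\setminus\{0\}\to\R/\Z$ with $\theta\circ f=\theta+\alpha$. If $K$ contains a Siegel disk centered at $0$, then $2\pi\theta$ extends the argument of a linearizing coordinate.
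\end{theorem}

\medskip\noindent{\bf Remark.} This series was introduced by P\'erez-Marco \cite{PM1}, who proved that it converges exactly when every non-linearizable germ of rotation number $\alpha$ has small cycles. It arises here for a different reason. It converges for every Brjuno number, so Ch\'eritat's guess is correct.

\section{The new ingredient}

\subsection{The tool}

Let $E(z)=\exp(2\pi iz)$. A \emph{polynomial field} of period $P$ and degree at most $k$ is a vector field
\[X(z)=1+\sum_{l=1}^k c_l\,E(lz/P).\]

\begin{proposition}\label{prop:wind}
There is an absolute constant $C$ such that, for every such field, $\Re z$ varies by at most $CP\log(k+2)$ along any trajectory of $\dot z=iX(z)$.
\end{proposition}

This is proved in Section~\ref{sec:wind}. Lemma~\ref{lem:finger}, a quantitative form of Ch\'eritat's use of Runge's theorem, shows conversely that such fields can wind by an amount of order $P\log k$ in a prescribed way.

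\subsection{Comments}

At scale $1/q_n$ our maps resemble the translation by $p_n/q_n$, composed with the flow of a field of period $1/q_n$ during the time $\alpha-p_n/q_n$. If the map is defined on a fixed domain, this field can have degree about $\log q_{n+1}$, up to powers of $q_n$. So scale $n$ can twist the boundary by about $(\log\log q_{n+1})/q_n$, and a pseudo circle needs an unbounded total twist.

The fields in \cite{Ch} do not vanish. Ours have zeros, so we cannot compose commuting flows as is done there. We use instead a surgery, which is a variant of the inverse renormalization of Yoccoz \cite{Y1} and P\'erez-Marco \cite{PM1}. The crooked shear is Handel's idea. The obstruction starts from P\'erez-Marco's external circle map and quasi-invariant curves \cite{PM2,PM3}; averages along orbits on these curves are also used in \cite{PM4}.

\section{Terminology}

We work in the coordinate $z$, with $w=E(z)$. Let $T_a(z)=z+a$, $\HH_y=\{\Im z>y\}$ and $\HH=\HH_0$. ``At the top'' means as $\Im z\to+\infty$. A map is \emph{equivariant} if it commutes with $T_1$. We put $\delta_n=q_n\alpha-p_n$, so that $1/(2q_{n+1})<|\delta_n|<1/q_{n+1}$. Constants $c,C>0$ are absolute unless we say otherwise.

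We use two consequences of the theorems of Koebe and Schwarz.
\begin{itemize}
\item[(K)] Let $\chi$ be univalent on $\HH_y$ and commute with $T_P$. Then $\chi-\id$ has a limit $a$ at the top, and $|\chi-\id-a|\le CP$ on $\overline{\HH}_{y+P}$. Moreover $cu\le|\chi'(t)|\le Cu^{-3}$, where $u=\min(1,(\Im t-y)/P)$.
\item[(S)] Let $u$ be holomorphic and $1$-periodic on $\HH_y$, and put $d=\Im z-y$. If $u$ is bounded, it converges at the top at the rate $e^{-2\pi d}$. If $|\Im u|\le b$, then $|u'(z)|\le Cb/d$ and $|u(z)-u(i\infty)|\le Cb\log(2+1/d)$.
\end{itemize}

A \emph{linearizer} of a polynomial field $X$ of period $P$ is a solution of $\psi'=X\circ\psi$ on an upper half plane that commutes with $T_P$. One exists, by inverting $\int dz/X$ near the top. It is univalent on every upper half plane to which it extends. Indeed $\psi(t_1)=\psi(t_2)$ would make $t_1-t_2$ a period of $\psi$, whereas $\psi$ is injective near the top.

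\section{The construction}

In this section we prove that (i) implies (ii).

\subsection{Fields with long fingers}

\begin{lemma}\label{lem:finger}
For each $\kappa\ge1$ there is $A\ge\kappa$ with the following property. Let $s:\R\to\R$ be $\kappa$-Lipschitz, let $\xi(z)=\Re z-s(\Im z)$, and let $H\ge2A$. Then there are a polynomial field $X$ of period $1$ and a linearizer $\psi$ of $X$, defined for $\Im t>H-e^{-AH}$, such that:
\begin{enumerate}
\item $|\psi(t)-t|\le A$ if $\Im t\ge H+1$;
\item $\Im\psi>1$, $|\xi\circ\psi-\xi|\le A$ and $|\psi'|\le e^{AH}$;
\item $\Im\psi(t)\le2$ for some $t$ with $\Im t=H$, and $\psi$ does not extend to $\HH_{H-1}$;
\item $\log|X(z)|\le e^{AH}(1+\max(0,-\Im z))$ for all $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here constants depend on $\kappa$. The coordinates $(\xi,\Im z)$ are bi-Lipschitz. Let
\[\Omega=\HH_H\cup\{\Im z>1,\ \dist(\xi(z),\Z)<1/4\},\]
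and let $\psi_0:\HH\to\Omega$ be conformal and equivariant. The domain $\Omega$ contains $\HH_H$ and has boundary points at height $H$. By (K) and Schwarz's lemma we can therefore normalize so that $\psi_0(t)=t+iH+O(1)$ for $\Im t\ge1$.

Consider the crosscuts $\{\xi=\xi_0,\ \Im z>H\}$ of $\Omega$, for $1/4<\xi_0<3/4$. Their parts below height $H+C$ have preimages in a set of bounded area. By the length-area inequality, one of these preimages has bounded length. The corresponding crosscut and its translates cut $\Omega$ into pieces on which both $\xi$ and $\Re\psi_0^{-1}$ have bounded oscillation. Hence $\xi(\psi_0(t))=\xi(t+iH)+O(1)$ on all of $\HH$.

The line $\xi=0$ has hyperbolic length $O(H)$ in $\Omega$ between the heights $2$ and $H+C$. So its point of height $2$ is $\psi_0(t_1)$ with $\Im t_1\ge5\sigma$, for a small number $\sigma=e^{-CH}$.

Let $Z=E(\psi_0(\overline{\HH}_\sigma))\cup\{0\}$. Let $g$ be the Green function of $\C\setminus Z$ with pole at infinity, seen as a function of $z$. We have $g\ge2\pi$ for $\Im z\le0$. By (K), $\psi_0(\overline{\HH}_\sigma)$ is at distance at least $c\sigma^2$ from $\partial\Omega$. From any point outside $\Omega$ we can move linearly away from $\partial\Omega$, and then down, along a line $\xi\in\frac12+\Z$ if necessary. This gives a Harnack chain of $O(H)$ disks that ends in $\{\Im z\le0\}$. Thus $g\ge2\rho$ outside $\Omega$, with $\rho=e^{-CH}$. By the minimum principle on $0<\Im t<\sigma$, we get $g\ge\rho$ outside $\psi_0(\HH_{\sigma/2})$.

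So $X_0=\psi_0'\circ\psi_0^{-1}$ is a holomorphic function of $w$ on $Z\cup\{g<\rho\}$. It equals $1$ at $w=0$, and $c\sigma\le|X_0|\le C\sigma^{-3}$. Its Faber coefficients for $Z$ are $O(\sigma^{-3}e^{-l\rho})$, and the $l$-th Faber polynomial of any continuum is $O(l)$ on that continuum \cite{KP}. Truncate the Faber series and adjust its constant term. We obtain a polynomial field $X$ of degree $k\le e^{CH}$ with $|X-X_0|\le\sigma^4$ on $Z$.

Let $\tau$ be the primitive of $\psi_0'/(X\circ\psi_0)$ on $\HH_\sigma$ such that $\tau-\id\to0$ at the top. By (S), $\tau$ is equivariant and $O(\sigma^3)$-close to the identity in the $C^1$ norm. Set
\[\psi(t)=\psi_0\circ\tau^{-1}(t-iH+4i\sigma),\qquad \Im t>H-\sigma.\]
This is a linearizer of $X$, and (1) and (2) follow from the above if $A$ is large. The value $\psi_0(t_1)$ is taken in $\HH_H$, so the minimum principle gives the first part of (3). If $\psi$ extended to $\HH_{H-1}$, then (K) and (1) would contradict this first part, since $H\ge2A$. Finally $X$ is bounded on $\HH_{H+C}$, so $|X(z)|\le Ce^{2\pi k(H+C-\Im z)}$ below this half plane. This gives (4).
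\end{proof}

\subsection{Keeping a fixed domain}

Fix $M\ge10$. In this subsection constants may depend on $M$. Let $\cF(\eps)$ be the set of equivariant holomorphic maps $F$ on $\HH_{-M}$ such that $|F-T_\alpha|\le\eps$ and $F-T_\alpha\to0$ at the top.

\begin{lemma}\label{lem:qc}
Let $0<P\le1$ and $\lambda\in\{\frac12,1\}$. Let $\mu$ be a $P$-periodic Beltrami coefficient that vanishes outside $\HH_{-M-2}$ and satisfies $|\mu(z)|\le\eps e^{-\lambda\Im z}$, with $\eps$ small. Then $\mu$ is the coefficient of a quasiconformal homeomorphism $U$ of $\C$ that commutes with $T_P$ and satisfies $|U(z)-z|\le C\eps e^{-\lambda\Im z/2}$.
\end{lemma}

\begin{proof}
Take a solution that commutes with $T_P$, and let $|z-z'|\le P$. By compactness, $U(z)-U(z')-(z-z')$ is $O(P)$ for all coefficients of norm at most $1/2$. By holomorphic dependence on $\mu$ and Schwarz's lemma, it is $O(P\|\mu\|_\infty)$.

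If $y=\Im z$ is large, write $U=U_2\circ U_1$, where the coefficient of $U_1$ is the restriction of $\mu$ to $\HH_{y/2}$. The map $U_2$ is conformal on a half plane whose boundary lies at least $y/4$ below $U_1(z)$. By the first estimate and (S), $U_2'=1+O(\eps e^{-y})$ near $U_1(z)$. Hence the increment of $U-\id$ between $z$ and $z'$ is $O(P\eps e^{-\lambda y/2})$. Sum these increments along vertical lines and normalize $U$ at the top.
\end{proof}

The next proposition says that any map very close to $T_\alpha$ can be inserted in the region where a polynomial field is linearizable.

\begin{proposition}\label{prop:transfer}
Let $n$ be large, put $q=q_n$ and $\beta=|\delta_n|$, and assume $q\le\beta^{-1/4}$. Let $X$ be a polynomial field of period $1/q$ with $|X|\le\beta^{-1/4}$ on $\HH_{-M-5}$. Let $\psi$ be a linearizer of $X$ that maps $\HH_{y-\sqrt\beta}$ into $\HH$, does not extend to $\HH$, and satisfies $|\psi-\id|\le1$ near the top.

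Then for each $G\in\cF(\beta^{10})$ there are $F\in\cF(\beta^{1/2})$ and an equivariant univalent map $\Theta$ on $\HH_{y-\beta}$ such that, on $\overline{\HH}_y$,
\[F\circ\Theta=\Theta\circ G,\qquad|\Theta-\psi|\le\beta^4,\qquad|\Theta'-\psi'|\le\beta^3.\]
\end{proposition}

\begin{proof}
Write $p=p_n$ and $\delta=\delta_n$. Let $y_*$ be the least height such that $\psi$ extends to $\HH_{y_*}$ with values in $\HH_{-M-4}$. Then $0\le y_*\le y-\sqrt\beta$, and $|\psi'|\le\beta^{-1/4}$ on $\HH_{y_*}$. The solution continues slightly below height $y_*$. By minimality there is thus a point $t_*=x_*+iy_*$ with $\Im\psi(t_*)=-M-4$. Let
\[\Sigma_r=\{t:\dist(\Re t,\,x_*+\Z/q)\le r\}.\]
The bound on $\psi'$ shows that
\begin{equation}\label{eq:cut}
t\in\Sigma_{5\beta}\cap\HH_{y_*}\ \text{ and }\ \psi(t)\in\HH_{-M-3}\quad\Longrightarrow\quad\Im t>y_*+\tfrac12\sqrt\beta.
\end{equation}

\emph{Step 1: pushing the perturbation into $\Sigma_{3\beta}$.} Write $B=G^q-p=T_\delta+b$. By (S), $b$ and $b'$ are $O(q\beta^{10}e^{-\Im t})$ on $\HH_{-5}$. For $x$ between $x_*$ and $x_*+\delta$ and $u>-4$, put
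\[J(x+iu)=x+iu+\frac{x-x_*}{\delta}\,b(x_*+iu).\]
Then $J(t+\delta)=B(J(t))$ on the line $\Re t=x_*$. Use this relation to extend $J$ to $|\Re t-x_*|\le2$. Both $J-\id$ and the Beltrami coefficient of $J$ are $O(q\beta^9e^{-\Im t})$, and the coefficient is $\beta$-periodic. Straighten it by Lemma~\ref{lem:qc}. We get a holomorphic map $L$ on $\{|\Re t-x_*|<1,\ \Im t>-3\}$ with
\[L\circ T_\delta=B\circ L,\qquad|L(t)-t|\le\beta^8e^{-\Im t/2}.\]

Each integer $l$ is uniquely of the form $jp+mq$ with $0\le j<q$. Define
\[Q_l=T_m\circ G^j\circ L\circ T_{-j\alpha-m}.\]
This map is holomorphic for $|\Re t-x_*-l/q|<1/2$ and $\Im t>-3$, and $|Q_l-\id|\le2\beta^8e^{-\Im t/2}$. We have $Q_{l+p}\circ T_\alpha=G\circ Q_l$. For $j<q-1$ this is the definition, and for $j=q-1$ it is the functional equation of $L$.

Glue the maps $Q_l$ by a $1/q$-periodic partition of unity in $\Re t$ with derivatives $O(1/\beta)$, so that the result $Q$ equals $Q_l$ on $x_*+[l/q+\beta,(l+1)/q-\beta]+i\R$. Then $Q$ is an equivariant diffeomorphism on $\HH_{-2}$, and $Q-\id$ and its differential are $O(\beta^7e^{-\Im t/2})$. It is holomorphic outside $\Sigma_\beta$. The map $\wt G=Q^{-1}\circ G\circ Q$ is defined on $\HH$, is $O(\beta^7)$-close to $T_\alpha$, and equals $T_\alpha$ outside $\Sigma_{3\beta}$.

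\emph{Step 2: surgery.} Let $F_*$ be $T_{p/q}$ composed with the flow of $X$ at time $\delta/q$. It is holomorphic on $\HH_{-M-3}$, where $|F_*-T_\alpha|\le2\beta^{3/4}$, and $F_*\circ\psi=\psi\circ T_\alpha$. On $\HH_{-M-2}$ define
\[\wt F=\psi\circ\wt G\circ\psi^{-1}\ \text{ on }\psi(\HH_{y_*}),\qquad\wt F=F_*\ \text{ elsewhere.}\]
By \eqref{eq:cut} this is well defined. The two formulas agree outside $\psi(\Sigma_{3\beta}\cap\HH_{y_*})$, and \eqref{eq:cut} shows that this set is closed in $\HH_{-M-2}$. So $\wt F$ is smooth, and $|\wt F-T_\alpha|\le3\beta^{3/4}$.

Let $\mu$ be the push-forward by $\psi$ of the Beltrami coefficient of $Q$ on $\psi(\HH_{y_*})\cap\HH_{-M-2}$, and $0$ elsewhere. It is invariant by $\wt F$ on $\HH_{-M-1}$. Inside $\psi(\HH_{y_*})$ this holds because $G$ is holomorphic. Outside, it holds because $F_*$ is holomorphic and sends no outside point into $\psi(\HH_{y_*})$.

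By (K) and injectivity, $\Im\psi(t)\le\Im t+C$. Hence $|\mu(z)|\le C\beta^7e^{-\Im z/2}$. Let $U$ be given by Lemma~\ref{lem:qc}, and put
\[F=U\circ\wt F\circ U^{-1},\qquad\Theta=U\circ\psi\circ Q^{-1}.\]
Both maps are holomorphic, $F\in\cF(\beta^{1/2})$, and $F\circ\Theta=\Theta\circ G$. On $\HH_{y-\beta}$ we have $|\Theta-\psi|\le\beta^4$, and Cauchy's inequality gives the last estimate.
\end{proof}

\subsection{Pseudo circles}

The pseudo circle is the plane continuum that is hereditarily indecomposable, circularly chainable and not chainable. It is unique up to homeomorphism \cite{Bi,Fe}.

A map $\Gamma$ from an interval to a metric space is \emph{$\eps$-crooked} if for all $x<x'$ there are $u,v$ with $x\le u\le v\le x'$, $\dist(\Gamma(u),\Gamma(x'))\le\eps$ and $\dist(\Gamma(v),\Gamma(x))\le\eps$. By the intermediate value theorem, this property survives precomposition with any continuous real function. The classical crooked chains \cite{Bi} give, for each $\eps$, a piecewise linear $\eps$-crooked map of an interval onto $[0,1]$.

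\begin{lemma}\label{lem:pc}
Let $K$ be a continuum that separates the plane. Assume that for each $\eps>0$ there are continuous maps $\pi:K\to\R/\Z$ and $\Gamma:\R/\Z\to\C$ such that $|\Gamma\circ\pi-\id|\le\eps$ and $\Gamma$ is $\eps$-crooked as a map on $\R$. Then $K$ is a pseudo circle.
\end{lemma}

\begin{proof}
Since $K$ separates the plane, it is not chainable. The fibers of $\pi$ have diameter at most $2\eps$. So $\pi$ is onto for small $\eps$, and $K$ is circularly chainable.

Suppose that $A,B$ are subcontinua with points $a\in A\setminus B$, $b\in B\setminus A$ and $c\in A\cap B$. Take $3\eps$ smaller than $\dist(a,B)$ and $\dist(b,A)$. Choose lifts $\tilde a,\tilde b,\tilde c$ of $\pi(a),\pi(b),\pi(c)$ such that $[\tilde a,\tilde c]$ projects into $\pi(A)$ and $[\tilde c,\tilde b]$ projects into $\pi(B)$. As $\pi(a)\notin\pi(B)$ and $\pi(b)\notin\pi(A)$, the point $\tilde c$ lies between the two others, say $\tilde a<\tilde c<\tilde b$. Let $u\le v$ be given by crookedness for $\tilde a<\tilde b$. If $u\le\tilde c$, then $\dist(b,A)\le3\eps$. Otherwise $v\ge\tilde c$, and $\dist(a,B)\le3\eps$. Both are impossible, so $K$ is hereditarily indecomposable.
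\end{proof}

\subsection{Assembling the scales}

Assume (i). Call $n$ \emph{admissible} if $\log\log q_{n+1}\ge\sqrt{q_n}$. Since $\sum q_n^{-1/2}<\infty$, the series in (i) still diverges when restricted to admissible $n$.

We will choose admissible integers $n_1<n_2<\cdots$ and heights $0=y_0<y_1<\cdots$. Put
\[r_j=1/q_{n_j},\qquad\beta_j=|\delta_{n_j}|,\qquad\Lambda_j=\log q_{n_j+1},\qquad\Pi_j=\Lambda_1\cdots\Lambda_j,\]
with $\Pi_0=1$. If $n_1$ is large, admissibility gives
\begin{equation}\label{eq:growth}
1/r_j\le(\log\Lambda_j)^2,\qquad r_{j+1}\le e^{-\Lambda_j},\qquad\Pi_j\le\Lambda_j^2,\qquad\beta_{j+1}^{1/2}\le\beta_j^{10}.
\end{equation}

\emph{Choice of the data.} The indices come in blocks $N_{k-1}<j\le N_k$, with $N_0=0$. Let $\eps_0=1$, and suppose the choices are made up to $N=N_{k-1}$. Take $0<\eps_k\le\eps_{k-1}/2$ with $\Pi_N\eps_k\le2^{-k}$. Take an $\eps_k$-crooked Lipschitz map $s:\R\to[0,1]$ that sends $[y_N,y_N+\eps_k/4]$ onto $[0,1]$. Let $\kappa\ge1$ be a Lipschitz constant of $s$, and let $A$ and $\xi$ be as in Lemma~\ref{lem:finger}.

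Let $n_{N+1},n_{N+2},\dots$ be consecutive admissible integers, starting from a very large one, and set
\[H_j=\min\Big(\frac{\log\Lambda_j}{2A},\ \frac{\eps_k}{4r_j}\Big),\qquad y_j=y_{j-1}+r_jH_j.\]
Let $N_k$ be the first index with $y_{N_k}\ge y_N+\eps_k/4$. It exists because the series diverges. Then $y_{N_k}\le y_N+\eps_k/2$, so $y_\infty=\lim y_j$ satisfies $y_\infty\le y_N+\eps_k$. If $n_{N+1}$ is large enough, then $H_j\ge2A$ and, by \eqref{eq:growth},
\begin{equation}\label{eq:ek}
e_k:=10A\sum_{N<j\le N_k}\Pi_{j-1}r_j\le\frac{\eps_k}{1000\kappa}.
\end{equation}

For $j$ in this block, apply Lemma~\ref{lem:finger} in the coordinate $(z-iy_{j-1})/r_j$, with $H=H_j$ and the rescaled function $s$. We get a field $X_j$ of period $r_j$ and a linearizer $\psi_j$. Since $e^{AH_j}\le\Lambda_j^{1/2}$, on $\HH_{-M-5}$ we have
\[\log|X_j|\le\Lambda_j^{1/2}\big(1+(M+6)/r_j\big)\le\Lambda_j/4.\]
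So Proposition~\ref{prop:transfer} applies to $X_j$ and $\psi_j$, with $y=y_j$.

\emph{The map.} For each $J$, start from $G=T_\alpha$ and apply Proposition~\ref{prop:transfer} for $j=J,J-1,\dots,1$. This is possible by \eqref{eq:growth}. Let $J\to\infty$ along a diagonal subsequence. We obtain maps $F_j\in\cF(\beta_{j+1}^{1/2})$ for $j\ge0$, and equivariant univalent maps $\Theta_j$ with $F_{j-1}\circ\Theta_j=\Theta_j\circ F_j$. The map $\Theta_j$ sends $\overline{\HH}_{y_j}$ into $\HH_{y_{j-1}}$ and is $\Lambda_j$-Lipschitz there. With $A$ and $\xi$ those of the block of $j$:
\begin{itemize}
\item[(P1)] $|\Theta_j(t)-t|\le2Ar_j$ if $\Im t\ge y_j+r_j$;
\item[(P2)] $|\xi\circ\Theta_j-\xi|\le2Ar_j$ on $\overline{\HH}_{y_j}$;
\item[(P3)] each point of $\R+iy_{j-1}$ is within $5r_j$ of $\Theta_j(\R+iy_j)$.
\end{itemize}

Write $\Theta_{l,j}=\Theta_{l+1}\circ\cdots\circ\Theta_j$. By (P1) and \eqref{eq:ek}, as $j\to\infty$ the maps $\Theta_{l,j}$ converge locally uniformly on $\HH_{y_\infty}$ to an equivariant univalent map $\Phi_l$. Since $F_j\to T_\alpha$, we have $F_0\circ\Phi_0=\Phi_0\circ T_\alpha$.

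The map $F_0$ is injective on $\HH_{-M+1}$, where its derivative is close to $1$. It projects by $E$ to an injective map $f$ on the disk of radius $e^{2\pi(M-1)}$. This map is conjugate to the rotation by $2\pi\alpha$ on the domain $\Delta=E(\Phi_0(\HH_{y_\infty}))\cup\{0\}$, which lies in the unit disk.

\emph{The boundary.} We check the hypothesis of Lemma~\ref{lem:pc} for $\partial\Delta$, working in the cylinder $\C/\Z$. Let $N=N_{k-1}$. By (P1), $\Phi_N$ moves points of $\HH_{y_N+2\eps_k}$ by less than $\eps_k$, so its image contains $\HH_{y_N+3\eps_k}$. As $\Phi_0=\Theta_{0,N}\circ\Phi_N$, we get
\[\partial\Delta\subset\Theta_{0,N}\big(\{y_N\le\Im t\le y_N+3\eps_k\}\big).\]
Put $\pi_N=\Re\Theta_{0,N}^{-1}$ and $\Gamma_N(x)=\Theta_{0,N}(x+iy_N)$. Then $|\Gamma_N\circ\pi_N-\id|\le3\cdot2^{-k}$ on $\partial\Delta$.

It remains to see that $\Gamma_{N'}$ is $C2^{-k}$-crooked, where $N'=N_k$. We have $\Gamma_{N'}=\Theta_{0,N}\circ\gamma$ with
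\[\gamma(x)=\Theta_{N,N'}(x+iy_{N'})=a(x)+ib(x).\]
Since $\Theta_{0,N}$ is $\Pi_N$-Lipschitz, it is enough to show that $\gamma$ is $C\eps_k$-crooked in $\C/\Z$. By (P2),
\begin{equation}\label{eq:shear}
|a(x)-x-s(b(x))+s(y_{N'})|\le e_k.
\end{equation}
By (P1), $\Theta_{N,N'}$ moves points of $\HH_{y_{N'}+2e_k}$ by at most $e_k$. So $b$ takes its values in $[y_N,y_N+\eps_k]$. Apply Koebe's theorem at height $y_{N'}+3e_k$, where $|\Theta_{N,N'}'|\le2$. It shows that each point of $\R+iy_{N'}$ is within $30e_k$ of the curve $\gamma$. By (P3), used once for each index of the block, each point of $\R+iy_N$ is within $e_k$ of $\gamma$.

Together with \eqref{eq:shear} and \eqref{eq:ek}, this shows that on every interval of length $\eps_k$ the function $b$ takes all values between $y_N+e_k$ and $y_{N'}-30e_k$. So on every such interval the values of $a$ are $C\eps_k$-dense in $\R/\Z$.

Now let $x<x'$. If $x'-x\ge2\eps_k$, this density provides suitable points $u\in[x,x+\eps_k]$ and $v\in[x'-\eps_k,x']$. If $x'-x<2\eps_k$, use \eqref{eq:shear} and the crookedness of $s\circ b$. Hence $\partial\Delta$ is a pseudo circle.

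If $\Delta$ were strictly contained in the Siegel disk of $f$, its boundary would be an analytic Jordan curve. So $\Delta$ is the Siegel disk, and (ii) holds.

\section{The obstruction}

\subsection{Proof of Proposition~\ref{prop:wind}}\label{sec:wind}

We may assume $P=1$, $k\ge1$ and $c_k\ne0$.

\emph{Step 1: a strip.} Extend a linearizer $\psi$ to the largest possible upper half plane. This is not the whole plane, for then $\psi$ would be a translation and $X$ would be constant. After translating $t$, the half plane is $\HH$ and $0$ is a singular point. Since $X$ is bounded on upper half planes, $\Im\psi(t)\to-\infty$ as $t\to0$. Near the lower end of the cylinder, $\int dz/X$ is a holomorphic function of $1/E(z)$ with a zero of order $k$. So $\psi(t)+(2\pi ik)^{-1}\log t$ is a power series in $t^{1/k}$.

Thus $\gamma=\psi(i\R_{>0})$ is a trajectory of $iX$ with vertical asymptotes at both ends, disjoint from its translates. Let $S$ be the region between $\gamma$ and $\gamma+1$. Every trajectory lies in a translate of $\overline S$.

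Let $\varphi$ map the strip $\{0<\Re\zeta<1\}$ conformally onto $S$, preserving the ends. We call $-\Im\zeta$ the \emph{depth} of $\varphi(\zeta)$. In the cylinder, a point of $\gamma$ has two depths, one for each side. Let $x(y)=\Re\varphi(\frac12-iy)$. The region $S$ lies between the translates by $\pm1$ of its center line $\varphi(\frac12+i\R)$. So it is enough to prove that the oscillation of $x$ is $O(\log(k+2))$. Since $S$ contains no disk of radius larger than $1/2$, Koebe's theorem shows that $x$ is $C$-Lipschitz.

\emph{Step 2: a subharmonic function.} Let $R(z)$ be the radius of the largest disk of complex times, centered at $0$, on which the solution of $\dot z=X(z)$ starting from $z$ is holomorphic. By Hartogs's theorem, $v=-\log R$ is a subharmonic function of $w=E(z)\in\C$. The function $e^v$ is continuous, because $R$ is lower semicontinuous, infinite at the equilibria, and $1$-Lipschitz in the local time coordinate elsewhere. We have $v\le k\log^+|w|+\text{const}$, so the measure $\mu=\Delta v$ has mass at most $2\pi k$. On $\HH$,
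\begin{equation}\label{eq:v}
-\log|t|\le v(\psi(t))\le-\log\Im t,
\end{equation}
with equality on the left near $i\R_{>0}$. So $v$ is harmonic near $\gamma$, has zero normal derivative on $\gamma$, and increases along $\gamma$ from top to bottom.

Therefore $V=v\circ\varphi$ extends by reflection to a subharmonic function on $\C/2\Z$. Let $\bar V(y)$ be its mean at depth $y$. This function is convex. Its derivative $N(y)$ is the $\mu$-mass of the part of $S$ of depth less than $y$, as there is no mass at $w=0$ by \eqref{eq:v}.

The map $\varphi^{-1}\circ\psi$, defined for $0<\Re t<1$, extends by reflection to a univalent map on $\HH$ that commutes with $T_2$. By (K) we can normalize $\varphi$ so that this map is $\id+O(1)$ on $\HH_2$. By \eqref{eq:v}, the horizontal mean of $v\circ\psi$ drops by at least $\log(4/\sqrt5)$ between the heights $2$ and $4$. So the part of the cylinder covered by $\psi(\HH_2)$ has mass at least $c$. Hence there is an absolute integer $j_0$ with $N(j_0)\ge c$. By (K) for $\psi$, the oscillation of $x$ on $(-\infty,j_0]$ is bounded.

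Since $\gamma$ has vertical asymptotes, $V$ grows at most linearly. By the Riesz representation, $V(\zeta)-\bar V(-\Im\zeta)$ is then the integral against $\Delta V$ of
\[\frac1{2\pi}\log\big|1-e^{\pm i\pi(\zeta-\zeta')}\big|,\]
where the sign gives the exponential modulus at most $1$. Put $m(y)=\int e^{-|y-y'|}\,dN(y')$. Bounding the kernel from above, and averaging its minimum over the depth, we get:
\begin{itemize}
\item[(U)] $V\le\bar V(y)+Cm(y)$ at all points of depth $y$;
\item[(L)] there is $y'\in[y,y+1]$ with $V\ge\bar V(y')-Cm(y)$ at all points of depth $y'$.
\end{itemize}

\emph{Step 3: calm intervals.} Let $\lambda=\log(1+N)$, and let $\eps$ be a small absolute constant. Call an integer $j\ge j_0$ \emph{calm} if $|\lambda(j')-\lambda(j)|\le\eps|j'-j|$ for all integers $j'$. By the weak type maximal inequality, only $O(\log(k+2))$ integers $j\ge j_0$ fail to be calm. If $j$ is calm, then $m(y)\le C\eps N(j)$ for $|y-j|\le1$.

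So $[j_0,\infty)$ consists of $O(\log(k+2))$ unit intervals and $O(\log(k+2))$ intervals $I$ of the following kind. For some $N_I>0$, we have $N_I\le N\le\frac54N_I$ on $I$, and the error terms in (U) and (L) are at most $N_I/10$ on $I$. As $x$ is Lipschitz, it is enough to bound its oscillation on each $I$ by an absolute constant. We may also discard a bounded neighborhood of the ends of $I$. From now on all depths considered are in $I$ and far enough from its ends.

\emph{Step 4: sublevel sets.} Let $D_y$ be the component of $\{v<\bar V(y)\}$ that contains $w=0$.

(a) \emph{$D_y$ contains every point having a depth $\le y-1$, and no point having a depth $\ge y+2$.} The first claim follows from (U) and the maximum principle. For the second, (L) gives a depth $y'\in[y+1,y+2]$ at which $V>\bar V(y)$. Since $v$ is monotone on $\gamma$, this inequality also holds on both sides of the strip below depth $y'$. So $D_y$ does not meet the boundary of the part of $S$ deeper than $y'$.

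In particular $D_y$ is bounded in the $w$-plane and simply connected, and $N_I\le\mu(D_y)\le\frac54N_I$.

(b) \emph{For an absolute constant $\ell$, the set $D_{y+\ell}\setminus D_y$ contains a horizontal circle of the cylinder.} Identify $D_{y+\ell}$ conformally with the unit disk, fixing $0$. There, $\bar V(y+\ell)-v$ is the Green potential of a measure of mass at most $\frac54N_I$. It exceeds $\ell N_I$ on the connected set $D_y$. Suppose that $D_y$ reaches radius $\rho$. Then it meets each circle of radius $r<\rho$, and on that circle the Green function with pole $a$ is at most $-\log|r-|a||$. Averaging over $r$ gives $\ell\le C(1+\log(1/\rho))$. So for large $\ell$ the set $D_y$ lies in a very small disk, and Koebe's theorem gives the circle.

(c) \emph{Points of $S$ with depth in $[y-1,y+2]$ have real part $x(y)+O(1)$.} Take horizontal circles in $D_{y-4}\setminus D_{y-4-\ell}$ and in $D_{y+4+\ell}\setminus D_{y+4}$. By (a), our points lie in the band between these circles, and all points of that band have depth $y+O(1)$. So the center line meets the lifted band only at real parts $x(y)+O(1)$. Since $S$ lies between the translates of the center line by $\pm1$, the claim follows.

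\emph{Step 5: a flux identity.} For $y<y'$ consider the function
\[W=(\bar V(y')-v)\mathbf 1_{D_{y'}}-(\bar V(y)-v)\mathbf 1_{D_y}.\]
It is constant near each end of the cylinder. Let $\nu_y$ be the balayage of $\mu|_{D_y}$ on $\partial D_y$, a positive measure of mass $\mu(D_y)$. Then $\Delta W=\nu_{y'}-\nu_y-\mu|_{D_{y'}\setminus D_y}$. The normal derivative of $W$ vanishes on $\gamma$, and $W$ is periodic. Hence
\[\int_S(\Re z-x(y))\,\Delta W=-\int_S\frac{\partial W}{\partial\Re z}=0.\]
Let $\Lambda$ be the maximum of $|x-x(y)|$ on $[y,y']$. By (a) and (c), the identity gives
\[N_I\,|x(y')-x(y)|\le CN_I+\tfrac14N_I(\Lambda+C).\]
Applying this with $y'$ replaced by a point where the maximum is attained, we get $\Lambda\le C$. \qed

\subsection{Coordinates near a Siegel compactum}

Let $K$ be a Siegel compactum of $f$, let $\wt K=E^{-1}(K)$, and let $\Psi$ be an equivariant conformal map from the lower half plane onto $\C\setminus\wt K$. By \cite[Theorem 2]{PM2}, $f$ induces in this coordinate an analytic circle diffeomorphism of rotation number $\alpha$. We choose the lift $F$ of $f$ so that the lift $g=\Psi^{-1}\circ F\circ\Psi$ has rotation number $\alpha$. Put
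\[A_n=F^{q_n}-p_n,\qquad m_n(x)=|g^{q_n}(x)-p_n-x|.\]

We use two known facts: $m_n\to0$ uniformly (Denjoy), and $m_n'\to0$ uniformly (\cite[Corollary 3.20]{Y2}; see also \cite{PM3}). Combined with the combinatorics of rotations, they give for large $n$
\[m_{n+1}\le2m_n,\qquad\sum_{0\le j<q_{n+1}}m_n(g^jx)\le1,\qquad\int_0^1\frac{dx}{m_n}\asymp q_{n+1}.\]
Moreover the gaps between the points $g^j(x)+\Z$, $0\le j<q_{n+1}$, are at most $4m_n$ in size. Here is a form of the Denjoy--Yoccoz lemma \cite{Y2,PM3}.

\begin{lemma}\label{lem:DY}
Let $R\ge2$. As $n\to\infty$, uniformly in $x\in\R$ and $0\le j\le q_{n+1}$, the map
\[G_j(u)=\frac{g^j(x+m_n(x)u)-g^j(x)}{m_n(g^jx)}\]
is defined for $|u|<R$ and tends to the identity in the $C^1$ norm.
\end{lemma}

\begin{proof}
Assume by induction that $|G_l'|\le2$ for $l<j$. Then $G_j$ is defined. By the chain rule its Schwarzian derivative is at most a constant, depending on $g$, times $\sum_{l<j}m_n(g^lx)^2\le\max m_n$. So $G_j$ is a M\"obius map composed with $\id+o(1)$. Now $g^j$ commutes with $g^{q_n}-p_n$ and with its inverse, and $m_n'\to0$. Hence $G_j(0)=0$, and $G_j$ sends points $\pm1+o(1)$ to points $\pm1+o(1)$. So the M\"obius map is $\id+o(1)$, which closes the induction.
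\end{proof}

For $D>0$ let
\[W_n(D)=\wt K\cup\{\Psi(x-is\,m_n(x)):\ x\in\R,\ 0<s<D\}.\]
This is the lift of a Jordan neighborhood of $K$. Let $\Theta_{n,D}:\HH\to W_n(D)$ be the equivariant conformal map such that $\Re(\Theta_{n,D}-\id)\to0$ at the top.

\begin{lemma}\label{lem:coord}
Let $\eta>0$, and let $D$ be large enough. For all large $n$ there is $h=h_{n,D}$ with $1/\eta\le hq_{n+1}\le CD$ such that, in the coordinate $\Theta_{n,D}^{-1}$:
\begin{enumerate}
\item[(a)] $W_n(D/2)\subset\HH_{4h}$, and $\partial W_n(D/4)$ lies below height $Ch$;
\item[(b)] for $0\le j\le q_{n+1}$, the map $F^j$ is defined on $\HH_h$ and satisfies
\[|\Im F^j(z)-\Im z|\le\eta h,\qquad|(F^j)'(z)-1|\le\eta h/\Im z;\]
\item[(c)] on $\HH_h$, we have $|A_n(z)-z-\delta_n|\le\eta|\delta_n|h/\Im z$ and $|A_{n+1}(z)-z|\le\eta h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cG=\Im\Theta_{n,D}^{-1}$. Since $m_n'\to0$, the collar $0<s<D$ is locally almost a straight strip. Let $h^*$ be the maximum of $\cG$ on the curve $\Gamma=\{s=D/2\}$. Then $\cG\le h^*$ for $s\ge D/2$. For small $\eps>0$, Beurling's estimate gives $\cG\le b:=C\sqrt\eps\,h^*$ for $s\ge(1-2\eps)D$.

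By Lemma~\ref{lem:DY}, for large $n$ and $j\le q_{n+1}$, the map $F^j$ is defined on $W_n((1-\eps)D)$ with values in $W_n(D)$. It sends the boundary into $\{(1-2\eps)D<s<D\}$. The maximum principle gives
\begin{equation}\label{eq:height}
|\cG\circ F^j-\cG|\le b\quad\text{on }W_n((1-\eps)D)\supset\{\cG>b\}.
\end{equation}

Take a point of $\Gamma$ where $\cG=h^*$. Its first $q_{n+1}$ iterates have $\cG\ge h^*/2$. In the external coordinate they come within $5m_n$ of every point of $\Gamma$, modulo $1$. By Harnack's inequality, $\cG\ge4h$ on $\Gamma$ with $h=ch^*$, and $\cG\le Ch$ on $\{s=D/4\}$. This proves (a). The modulus of the annulus $\{D/2<s<D\}$ thus lies between $4h$ and $h^*$. It is also comparable to $D/\int_0^1dx/m_n$. Hence $h\asymp D/q_{n+1}$. For small $\eps$, (b) follows from \eqref{eq:height} and (S).

Put $P=1/q_{n+1}$. By Beurling's estimate again, there is an absolute $\eps_0$ such that $\HH_{h/2}\subset W_n((1-\eps_0)D)$. On the boundary of the latter domain, $A_n$ and $A_{n+1}$ move points by at most $3m_n$ in the external coordinate, by Lemma~\ref{lem:DY}. By Koebe's theorem they move them by at most $Ch^*/D\le CP$ in our coordinate. By the maximum principle,
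\begin{equation}\label{eq:disp}
|A_n-\id|\le CP\quad\text{and}\quad|A_{n+1}-\id|\le CP\quad\text{on }\HH_{h/2}.
\end{equation}
For large $D$ this gives the second part of (c). It also shows that the limit of $F-\id$ at the top, known so far only modulo $1$, is $\alpha$.

Let $d=A_n-\id$, and let $z$ have height $y\ge h$. For $j<q_{n+1}$,
\[d(F^jz)=F^j(A_nz)-F^j(z)=d(z)+O(Pb/y).\]
Order the points $F^j(z)+m$, for $0\le j<q_{n+1}$ and $m\in\Z$, like the numbers $j\alpha+m$. Two consecutive points are related by $A_n$ or by $A_{n+1}^{-1}A_n$, so they are $CP$-close by \eqref{eq:disp}. All these points have height $y+O(b)$. So every point $z'$ of height $y$ is within $C(P+b)$ of one of them. Since $d'=O(P/y)$ there, we get $d(z')=d(z)+O(P(P+b)/y)$. The mean of $d$ at height $y$ is $\delta_n$. As $P+b\le C(1/D+\sqrt\eps)h$, this proves (c).
\end{proof}

\subsection{From one scale to the next}

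Fix a small absolute constant $\eta$, and fix $D$ such that Lemma~\ref{lem:coord} applies to both $D$ and $4D$. On $\wt K$ consider the continuous functions
\[\theta_n=\Re\Theta_{n,D}^{-1},\qquad\hat\theta_n=\Re\Theta_{n,4D}^{-1}.\]

\begin{lemma}\label{lem:step}
There is a constant $C_D$ such that, for large $n$ and everywhere on $\wt K$,
\[|\theta_{n+1}-\theta_n|\le C_D\,\frac{\log\log q_{n+2}+\log q_{n+1}}{q_{n+1}}.\]
\end{lemma}

\begin{proof}
Put $q=q_{n+1}$, $p=p_{n+1}$, $\delta=\delta_{n+1}$ and $B=A_{n+1}$. Put also $h=h_{n,4D}$ and $h'=h_{n+1,D}$, so that $|\delta|\le\eta h'$.

By (a) and the maximum principle, $\Theta_{n,4D}^{-1}\circ\Theta_{n,D}-\id$ has imaginary part $O(h)$. So (S) gives $|\theta_n-\hat\theta_n|\le C_D(\log q)/q$. It remains to compare $\hat\theta_n$ with $\theta_{n+1}$.

Write $z$ for the coordinate $\Theta_{n,4D}^{-1}$ and $t$ for the coordinate $\Theta_{n+1,D}^{-1}$. Since $W_{n+1}(D)\subset W_n(2D)$, the change of coordinate $z=\psi(t)$ maps $\HH$ into $\HH_{4h}$. We will show that, after a small correction, $\psi$ is almost a linearizer of a polynomial field.

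In the coordinate $z$, let $d=B-\id$ and
\[L=\frac1q\sum_{j=0}^{q-1}(F^j-j\alpha).\]
By (b), $|L'-1|\le\eta$ and $|\Im(L-\id)|\le\eta h$ on $\HH_h$. So $L$ is univalent, its image contains $\HH_{2h}$, and $\chi=L\circ\psi$ maps $\HH$ into $\HH_{3h}$. Also
\begin{equation}\label{eq:L}
L\circ F=L+p/q+d/q.
\end{equation}
On $\HH_{2h}$ define
\[X_0(u)=\frac1{q\delta}\sum_{j=0}^{q-1}d\big(L^{-1}(u+jp/q)\big).\]
This function has period $1/q$ and tends to $1$ at the top. By (c) it is bounded by $1/|\delta|$.

Let $\Im t\ge2h'$. Put $z=\psi(t)$, $z_j=F^j(z)$ and $z_j^*=L^{-1}(L(z)+jp/q)$. By (b),
\[d(z_j)=F^j(Bz)-F^j(z)=d(z)(1+O(\eta)).\]
So \eqref{eq:L} gives $|z_j^*-z_j|\le2|d(z)|$. In the coordinate $t$, part (c) at level $n+1$ says that $B(t)-t=\delta(1+O(\eta h'/\Im t))$.

Now apply Koebe's theorems to the univalent maps $F^j\circ\psi$ on $\HH$. They give first $|d(z)|\le C|\delta\,\psi'(t)|$, and then $z_j^*=F^j\psi(t_j)$ with $|t_j-t|\le C|\delta|$. Finally
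\[d(z_j^*)=F^j\psi(Bt_j)-F^j\psi(t_j)=\delta\,(F^j\circ\psi)'(t)\,\big(1+O(\eta h'/\Im t)\big).\]
Averaging over $j$, and using $(F^j)'=1+O(\eta)$, we obtain
\[X_0(\chi(t))=\chi'(t)\big(1+O(\eta h'/\Im t)\big).\]

Let $X$ be the Fourier sum of $X_0$ of degree $k=\lceil4\log(1/|\delta|)\rceil$. It is a polynomial field of period $1/q$. Since $qh\ge1$, we have $|X-X_0|\le|\delta|^3$ on $\HH_{3h}$. By (K), $|\chi'|\ge c|\delta|$ on $\HH_{2h'}$. So the pulled back field $Y=(X\circ\chi)/\chi'$ satisfies
\[|Y-1|\le C\eta h'/\Im t\qquad\text{for }2h'\le\Im t\le1.\]
By (S), $|Y-1|\le C\eta h'e^{-\Im t}$ for $\Im t\ge1$.

Take a point of $\wt K$, with coordinate $t_0\in\HH_{4h'}$. The trajectory of $iY$ starting from $t_0$ goes to the top, and its real part varies by $O(h'\log(1/h'))$. Its image by $\chi$ is a trajectory of $iX$. By Proposition~\ref{prop:wind}, the real part of that image varies by $O(\log(k+2)/q)$. Since $\Re(\chi-\id)\to0$ at the top,
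\[|\Re(\chi(t_0)-t_0)|\le C\,\frac{\log\log q_{n+2}}{q}+Ch'\log\frac1{h'}.\]
By (S), $L-\id=O(h\log(1/h))$ on $\HH_{4h}$. So the same bound holds for $\Re(\psi(t_0)-t_0)$, up to a term $C_D(\log q)/q$. This quantity is $\hat\theta_n-\theta_{n+1}$ at our point.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
The series $\sum(\log q_n)/q_n$ always converges. By Lemma~\ref{lem:step}, $\theta_n$ converges uniformly on $\wt K$ to a continuous function $\theta$ with $\theta\circ T_1=\theta+1$. By (b) and (S),
\[|\theta_n\circ F-\theta_n-\alpha|\le C_D(\log q_{n+1})/q_{n+1}.\]
So $\theta\circ F=\theta+\alpha$, and $\theta$ projects to the required map.

Suppose that $\Phi:\HH\to\wt K$ is equivariant, univalent, and conjugates $T_\alpha$ to $F$. The function $\theta\circ\Phi-\Re$ is harmonic, bounded at the top, and invariant by $T_1$ and $T_\alpha$. So it is constant.
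\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We proved that (i) implies (ii), and (ii) clearly implies (iii). Assume that (i) fails, and let $\Delta$ be a Siegel disk compactly contained in a simply connected domain on which $f$ is injective. The union $K$ of $\overline\Delta$ and its bounded complementary components is a Siegel compactum.

Cut the unit circle into two closed half circles. The cluster sets of the linearizing parametrization of $\Delta$ along these arcs are two continua whose union is $\partial\Delta$. By Theorem~\ref{thm:tame}, $\theta$ maps each of them onto a half circle, so neither is all of $\partial\Delta$. Hence $\partial\Delta$ is decomposable, and (iii) fails.
\end{proof}

\section{Conclusion}

In the construction $M$ is arbitrary and $n_1$ can be as large as we like. So, for any $\alpha$ satisfying (i), the map $f$ can be taken arbitrarily close to the rotation on any given disk. The last proof shows that the conclusion of Theorem~\ref{thm:tame} fails for these maps, so the arithmetic condition in that theorem is optimal as well. Together with \cite{PM1}, Theorem~\ref{thm:main} says that a rotation number allows a pseudo circle boundary for an injective map if and only if it allows a non-linearizable germ without small cycles.

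Two parts of Herman's question are not settled here. A tame boundary is not a priori locally connected, and we do not determine which rotation numbers allow a tame boundary that is not a Jordan curve. Also, the obstruction uses injectivity through the external circle map. It says nothing about Siegel disks with a critical point on their boundary.

\end{document}
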